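# The multicolour Ramsey number of the triangle is at least $k^{k/2-o(k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $R_k(3)\ge\big(c\sqrt k/(\log k)^{5/2}\big)^k$. This improves OpenAI's recent bound $k^{k/3-o(k)}$ by a superexponential factor. We also show that the exponent $1/2$ is optimal for a class of colourings containing both constructions. As consequences, we settle the Erdős–Graham problem comparing odd cycles with triangles for all odd cycles of length at least 7, and we bound from below the Shannon capacity of iterated Mycielskians. The new idea is that the hat-guessing game underlying these colourings can be played with stopping times.

## 1. Introduction

Let $R_k(H)$ be the least $N$ such that every $k$-colouring of the edges of $K_N$ contains a monochromatic copy of $H$. Write $R_k(3)=R_k(K_3)$ and $[n]=\{1,\dots,n\}$. The symbol $\log$ denotes the binary logarithm.

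The OR-power $G^k$ of a graph $G$ has vertex set $V(G)^k$, and two tuples are adjacent if they are adjacent in some coordinate. The Shannon capacity of $G$, in this convention, is $C_{\rm OR}(G)=\sup_k\omega(G^k)^{1/k}$. By [7] (see also [3]), the maximum of $\omega(G^k)$ over triangle-free graphs $G$ is $R_k(3)-1$. So $R_k(3)$ measures how much can be sent without error in $k$ uses of a channel that conveys only one bit in a single use.

Csonka and Simonyi [6] studied how the Mycielski construction $M$ increases capacity. Their final question was whether $C_{\rm OR}(M^h(K_2))$ is bounded. This is equivalent to Erdős's question of whether $R_k(3)^{1/k}$ is bounded.

### Previous results

The upper bound $R_k(3)\le 3\cdot k!$ is classical [9], and only its constant factor has been improved. Until 2026 the best lower bound was $380^{k/5-O(1)}$, due to Ageron et al. [1]. In August 2026, OpenAI [11] answered Erdős's question by proving
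$$R_k(3)\ge k^{k/3-o(k)}.$$
To my knowledge this is the best previous lower bound.

For longer odd cycles, Steiner [12] adapted that construction to obtain superexponential lower bounds. Axenovich, Cames van Batenburg, Janzer, Michel and Rundström [4] proved that, for all positive integers $k$ and $p$,
$$R_k(C_{2p+1})\le(4p-2)^k\,k^{k/p}+1.\tag{1}$$

### New results

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every $k\ge2$,*
$$R_k(3)\ \ge\ \left(\frac{c\sqrt k}{(\log k)^{5/2}}\right)^{k}.$$

To state the matching limitation, we describe the type of colouring used. The *classes* of a word $u\in[n]^m$ are
$$P_j(u)=\{a\in[m]:u(a)=j\},\qquad j\in[n].$$
Two distinct words $u,v$ *split at* the least $j$ for which $P_j(u)\ne P_j(v)$.

A *first-split colouring* of a family $\mathcal F\subseteq[n]^m$ gives each pair $uv$ a colour $a\in P_j(u)\,\triangle\,P_j(v)$, where $j$ is the level at which the pair splits. Since the earlier classes agree, this colour satisfies
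$$u(a)\ne v(a)\qquad\text{and}\qquad\min\{u(a),v(a)\}=j.\tag{2}$$

The recursive palette colouring of [11] and our colouring are both of this type, with $n$ at most the number of colours.

**Theorem 2.** *Let $n\le2^{\sqrt k}$. If $\mathcal F\subseteq[n]^k$ has a first-split colouring with no monochromatic triangle, then $|\mathcal F|\le(12\sqrt k)^k$.*

Thus the largest such colouring has $k^{k/2+o(k)}$ vertices.

A problem of Erdős and Graham [8] asks for a proof that $R_k(C_{2p+1})/R_k(3)\to0$ for every fixed $p\ge2$. The bound of [11], together with (1), gives this for $p\ge4$. Theorem 1 also covers the 7-cycle.

**Corollary 3.** *For every fixed $p\ge3$,*
$$\frac{R_k(C_{2p+1})}{R_k(3)}\le k^{-(1/2-1/p-o(1))k}\longrightarrow0 .$$

We also obtain a quantitative answer to the question of Csonka and Simonyi.

**Corollary 4.** *There is $c'>0$ such that, for all large $h$,*
$$C_{\rm OR}(M^h(K_2))\ge c'\,\frac{\sqrt{\log h}}{(\log\log h)^3}.$$

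We do not close the gap between $k^{k/2-o(k)}$ and $k!$ for unrestricted colourings. The case $C_5$ of the Erdős–Graham problem also remains open.

### The idea, and what is borrowed

The framework comes from [11]. Vertices are grouped recursively according to the colours they omit, and edges between two groups are coloured using a two-team hat-guessing strategy with $n$ possible hat values. If each team has $s$ players, the construction uses about $ns$ colours and gains a factor of about $n$ per colour, up to logarithmic factors.

The known strategy [2, 5] works as follows. The first team bases its guesses on a *seed*, consisting of some of the second team's hats. If all these guesses fail, the second team can confine the seed to a list of $n^{1+o(1)}$ possibilities. It then spends one player on each possibility. The seed must therefore contain $n^{1+o(1)}$ hats, which makes the first team as large as $n^{2+o(1)}$. This is the source of the exponent $1/3$.

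We observe that simultaneous guessing is more than the colouring needs. Think of the classes $P_1(v),P_2(v),\dots$ as being revealed in order. A guess that $v(a)=j$ may depend on everything revealed before time $j$, and it still creates no monochromatic triangle.

The second team can then use a version of the halving algorithm from online learning [10]. It needs only $O(\log n)$ players, provided that their hats are revealed at different times. We arrange this by thinning the vertex set. The seed now has polylogarithmic length, and $s=n^{1+o(1)}$ suffices.

The proofs of Theorems 1 and 2 are self-contained.

## 2. Three lemmas

Let $k$ be sufficiently large, and put
$$\ell=\lceil\log k\rceil,\qquad n=\Big\lfloor\sqrt{k/(12\ell^3)}\Big\rfloor,\qquad t=\lfloor k/n\rfloor,$$
$$m=nt,\qquad r=2\ell,\qquad s=6n\ell^2 .$$
Then
$$t\ge2s\ell,\qquad k-n<m\le k,\qquad n\ge90\ell,\qquad\lceil2n\ln n\rceil\le k.\tag{3}$$
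The colours will be the elements of $[m]$.

A *trace* is a sequence $\sigma\in([m]\cup\{*\})^n$ that has exactly $r$ entries other than $*$, these $r$ entries being distinct. Traces will serve as seeds. The set $\Sigma$ of all traces satisfies
$$|\Sigma|\le(nm)^r\le k^{2r}\le2^{4\ell^2}.$$
Since $8\ln2<6$, it follows that
$$s>2n\ln|\Sigma|.\tag{4}$$

### 2.1 Short lists

The first lemma is the standard random construction for zero-error list decoding; compare [2, 5, 11].

**Lemma 5.** *There is a map $F:\Sigma\to[n]^s$ such that, for every $x\in[n]^s$, the list*
$$\Lambda(x)=\{\sigma\in\Sigma:\ F(\sigma)_i\ne x_i\text{ for all }i\in[s]\}$$
*has fewer than $k$ members.*

*Proof.* Let $L=\lceil2n\ln n\rceil$, and choose all entries $F(\sigma)_i$ independently and uniformly from $[n]$.

Fix $L$ distinct traces. The probability that their images omit some value in a given coordinate is at most
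$$n(1-1/n)^L\le ne^{-L/n}\le e^{-L/(2n)}.$$
So the probability that some $L$ traces omit a value in every coordinate is at most $|\Sigma|^Le^{-sL/(2n)}$. By (4), this is less than 1.

Choose $F$ for which this does not happen. The images of the members of $\Lambda(x)$ omit $x_i$ in coordinate $i$, for every $i$. Hence $|\Lambda(x)|<L\le k$. ∎

### 2.2 Guessing at a stopping time

Let $\Lambda\subseteq\Sigma$ and $\sigma\in\Sigma$. For $1\le j\le n+1$, put
$$\Lambda_j(\sigma)=\{\lambda\in\Lambda:\lambda_i=\sigma_i\text{ for all }i<j\}.$$
A symbol $b$ is *favoured at time* $j\in[n]$ if strictly more than half of the members $\lambda$ of $\Lambda_j(\sigma)$ have $\lambda_j=b$. At most one symbol is favoured at any time.

For $b\in[m]$, let $\tau_b(\Lambda,\sigma)$ be the first time at which $b$ is favoured, or $\infty$ if there is no such time.

**Lemma 6.**

*(a) If $\tau_b(\Lambda,\sigma)=j<\infty$ and $\sigma'_i=\sigma_i$ for all $i<j$, then $\tau_b(\Lambda,\sigma')=j$.*

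*(b) If $\sigma\in\Lambda$ and $|\Lambda|<k$, then there are $b\in[m]$ and $j\in[n]$ with $\sigma_j=b$ and $\tau_b(\Lambda,\sigma)=j$.*

*Proof.* (a) We have $\Lambda_i(\sigma)=\Lambda_i(\sigma')$ for all $i\le j$. So the favoured symbols are the same up to and including time $j$.

(b) Write $\Lambda_j=\Lambda_j(\sigma)$. These sets are nested and all contain $\sigma$. Call $j\in[n]$ a *halving time* if $|\Lambda_{j+1}|\le|\Lambda_j|/2$. Equivalently, $\sigma_j$ is not favoured at time $j$. The number of halving times is at most $\log|\Lambda|$, which is less than $\ell$.

At each halving time $j$, mark the symbol $\sigma_j$, and also mark the symbol favoured at time $j$ if there is one. Fewer than $2\ell=r$ symbols are marked. The trace $\sigma$ contains $r$ distinct elements of $[m]$, so one of them, say $b=\sigma_j$, is unmarked.

Since $b$ is unmarked, $j$ is not a halving time. Thus $b$ is favoured at time $j$. Suppose that $b$ were also favoured at a time $i<j$. As $\sigma_i\ne b$, that would be a halving time, and $b$ would have been marked. Therefore $\tau_b(\Lambda,\sigma)=j$. ∎

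We obtain traces from words as follows. Suppose that $v\in[n]^m$ takes at least $r$ distinct values on a set $B\subseteq[m]$. Define $\operatorname{tr}_B(v)\in\Sigma$ by
$$\operatorname{tr}_B(v)_j=\begin{cases}\min\big(B\cap P_j(v)\big)&\text{if $j$ is one of the $r$ smallest elements of $v(B)$,}\\ *&\text{otherwise.}\end{cases}$$
Two properties are immediate from the definition.

- **(T1)** If $\operatorname{tr}_B(v)_j=b\ne*$, then $b\in B$ and $v(b)=j$.
- **(T2)** The entry $\operatorname{tr}_B(v)_j$ depends only on $B$ and $P_1(v),\dots,P_j(v)$.

### 2.3 The vertex set

Call a word in $[n]^m$ *balanced* if all its classes have size $t$.

**Lemma 7.** *There is a family $\mathcal F$ of at least $\big(n/(90\ell)\big)^m$ balanced words with the following property. Whenever $u,v\in\mathcal F$ split at $j$,*

*(i) $|P_j(u)\setminus P_j(v)|\ge s$, and*

*(ii) $v$ takes at least $r$ distinct values on $P_j(u)\setminus P_j(v)$.*

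*Proof.* Let $v$ be balanced and $j\in[n]$. Call a $t$-subset $P\subseteq[m]$ *close to $(v,j)$* if $|P\setminus P_j(v)|<s$, or if $P$ lies in the union of some $r$ classes of $v$. In particular, $P_j(v)$ is close to $(v,j)$.

By (3), the number of sets of the first kind is at most
$$\sum_{i<s}\binom ti\binom{m-t}i\le k^{2s}\le2^{2s\ell}\le2^t.$$
The number of sets of the second kind is at most
$$\binom nr\binom{rt}t\le2^{r\ell}(er)^t\le(2er)^t.$$
Since $r\ge4$, at most $Z=(6r)^t$ sets are close to $(v,j)$.

Choose random families $\mathcal P_1,\dots,\mathcal P_n$ by placing each $t$-subset of $[m]$ in each family independently with probability $1/Z$. Call a balanced word $v$ *good* if, for every $j$, the family $\mathcal P_j$ contains $P_j(v)$ and no other set close to $(v,j)$. The probability that $v$ is good is at least
$$\Big(\tfrac1Z\big(1-\tfrac1Z\big)^{Z-1}\Big)^n\ge(eZ)^{-n}.$$

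There are $m!/(t!)^n\ge(m/e)^m/t^m=(n/e)^m$ balanced words. So for some choice of the families, the set $\mathcal F$ of good words satisfies
$$|\mathcal F|\ge\Big(\frac ne\Big)^me^{-n}(6r)^{-m}\ge\Big(\frac n{6e^2r}\Big)^m\ge\Big(\frac n{90\ell}\Big)^m.$$

Suppose that $u,v\in\mathcal F$ split at $j$. Then $P_j(u)$ belongs to $\mathcal P_j$ and differs from $P_j(v)$, so it is not close to $(v,j)$. This gives (i). It also shows that $v$ takes at least $r+1$ values on $P_j(u)$. Deleting $P_j(v)$ removes only the value $j$, which gives (ii). ∎

## 3. Proof of Theorem 1

Fix $F$ from Lemma 5, $\mathcal F$ from Lemma 7, and a linear order $\prec$ on the $t$-subsets of $[m]$.

### The colouring

Consider two words of $\mathcal F$ that split at $j$. Name them $u$ and $v$ so that
$$P:=P_j(u)\ \prec\ Q:=P_j(v).$$
Let $a_1<\dots<a_s$ be the $s$ smallest elements of $Q\setminus P$. They exist by Lemma 7(i), applied to the pair $(v,u)$. Put
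$$x=\big(u(a_1),\dots,u(a_s)\big),\qquad\sigma=\operatorname{tr}_{P\setminus Q}(v).$$
The trace is defined by Lemma 7(ii). Note that $x$ depends only on $P$, $Q$ and $u$, while $\sigma$ depends only on $P$, $Q$ and $v$.

**Rule I.** If $x_i=F(\sigma)_i$ for some $i$, give $uv$ the colour $a_i$ for the least such $i$.

**Rule II.** Otherwise, give $uv$ the least colour $b\in P\setminus Q$ such that
$$\tau_b(\Lambda(x),\sigma)=v(b).$$

Such a colour $b$ exists. Indeed, if Rule I does not apply, then $\sigma\in\Lambda(x)$, and $|\Lambda(x)|<k$ by Lemma 5. Lemma 6(b) and (T1) then provide $b$.

Rule I uses colours in $Q\setminus P$, and Rule II uses colours in $P\setminus Q$. In particular, this is a first-split colouring.

### There is no monochromatic triangle

Suppose that three words form a triangle of colour $a$. Let $j$ be the least level at which their classes are not all equal.

If the three $j$-th classes are distinct, then all three pairs split at $j$. So $a$ lies in exactly one of every two of these three sets, which is impossible.

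We may therefore name the words $w,w',z$ so that $P_j(w)=P_j(w')\ne P_j(z)$. The pairs $wz$ and $w'z$ split at $j$, and the pair $ww'$ splits at some $j'>j$. By (2), after exchanging $w$ and $w'$ if necessary,
$$w(a)=j'<w'(a).\tag{5}$$
In particular $a\notin P_j(w)$. Since $wz$ has colour $a$, it follows that
$$a\in P_j(z)\setminus P_j(w).$$

*Case 1: $P_j(w)\prec P_j(z)$.* For both edges $wz$ and $w'z$, the word $z$ plays the role of $v$. The two edges therefore have the same $P$, $Q$, $a_1,\dots,a_s$ and $\sigma$. As $a\in Q\setminus P$, both were coloured by Rule I. Writing $a=a_i$, we get
$$w(a)=F(\sigma)_i=w'(a),$$
contrary to (5).

*Case 2: $P_j(z)\prec P_j(w)$.* For both edges, $z$ plays the role of $u$. The two edges therefore have the same $P$, $Q$ and $x$. As $a\in P\setminus Q$, both were coloured by Rule II. Put $\sigma=\operatorname{tr}_{P\setminus Q}(w)$ and $\sigma'=\operatorname{tr}_{P\setminus Q}(w')$. Then
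$$\tau_a(\Lambda(x),\sigma)=w(a)=j',\qquad\tau_a(\Lambda(x),\sigma')=w'(a).$$
The words $w$ and $w'$ have the same classes before level $j'$. By (T2), $\sigma$ and $\sigma'$ agree before position $j'$. Lemma 6(a) now gives $\tau_a(\Lambda(x),\sigma')=j'$. Hence $w'(a)=j'$, again contrary to (5).

### Counting the vertices

The colouring uses at most $m\le k$ colours, so $R_k(3)>|\mathcal F|$. We have $1\le n/(90\ell)\le k$, $m>k-n$ and $k^n\le2^{n\ell}\le2^k$. Therefore, for all sufficiently large $k$,
$$R_k(3)>\Big(\frac n{90\ell}\Big)^{k-n}\ge\Big(\frac n{180\ell}\Big)^k\ge\left(\frac{\sqrt k}{720\,\ell^{5/2}}\right)^k.$$
Decreasing $c$ takes care of the remaining values of $k$. ∎

## 4. Proof of Theorem 2

Put $q=12\sqrt k$. We prove the following statement by induction on $d$. The case $d=k$ is the theorem.

> If all edges inside $U\subseteq\mathcal F$ have colours in a set $C\subseteq[k]$ of size $d$, then $|U|\le q^d$.

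For $d=0$ we have $|U|\le1$. Let $d\ge1$. For $u\in U$, define
$$j(u)=\min_{a\in C}u(a),\qquad S(u)=\{a\in C:u(a)=j(u)\}.$$
The set $S(u)$ is nonempty. Call $(j(u),S(u))$ the *type* of $u$. We use three observations.

**(A)** *At most $q^{d-|S|}$ words of $U$ have type $(j,S)$.* Such words agree on $S$. By (2), no edge between them has a colour in $S$, so the induction hypothesis applies.

**(B)** *For $a\in C$, each $u\in U$ has at most $q^{d-1}$ neighbours of colour $a$ in $U$.* These neighbours span no edge of colour $a$, so the induction hypothesis applies again.

**(C)** *If $u,v\in U$ have different types, then the colour $a$ of $uv$ lies in $S(u)\cup S(v)$.* Let $j=\min\{j(u),j(v)\}$. Since the types differ, $P_j(u)\cap C\ne P_j(v)\cap C$. So $u$ and $v$ split at a level at most $j$. By (2), one of the two words, say $u$, has $u(a)\le j\le j(u)$. As $a\in C$, this means that $a\in S(u)$.

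We first count the words with $|S(u)|>\sqrt k$. For $i>\sqrt k$,
$$\binom kiq^{-i}\le\Big(\frac{ek}{iq}\Big)^i\le4^{-i}.$$
By (A), the number of these words is at most
$$n\sum_{i>\sqrt k}\binom kiq^{d-i}\le2^{\sqrt k}\cdot\frac43\cdot4^{-\sqrt k}\,q^d\le\frac23\,q^d.$$

Let $W$ be the set of remaining words, and count the ordered pairs in $W\times W$. By (A), at most $|W|q^{d-1}$ pairs have equal types. By (B) and (C), at most $2|W|\sqrt k\,q^{d-1}$ pairs have different types. Hence
$$|W|\le(2\sqrt k+1)q^{d-1}\le\frac14\,q^d.$$
Altogether, $|U|\le\big(\frac23+\frac14\big)q^d\le q^d$. ∎

## 5. Proofs of the corollaries

**Proof of Corollary 3.** Divide (1) by the bound of Theorem 1. ∎

**Proof of Corollary 4.** Recall that $M(H)$ has vertex set $(V(H)\times\{0,1\})\cup\{z\}$. For every edge $vw$ of $H$, the vertex $(v,0)$ is adjacent to $(w,0)$ and $(w,1)$. The vertex $z$ is adjacent to every $(v,1)$.

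We use the known fact that every triangle-free graph $G$ with at most $h$ vertices has a homomorphism to $M^h(K_2)$. It follows by induction on $h$. Choose a vertex $y$ and a homomorphism $\varphi:G-y\to M^{h-1}(K_2)$. Send $y$ to $z$, each neighbour $v$ of $y$ to $(\varphi(v),1)$, and every other vertex $v$ to $(\varphi(v),0)$. This is a homomorphism because the neighbourhood of $y$ is independent.

Given large $h$, put
$$k=\left\lfloor\frac{\log h}{2\log\log h}\right\rfloor,\qquad N=R_k(3)-1.$$
Take a $k$-colouring of $K_N$ with no monochromatic triangle. Let $G$ be the disjoint union of its $k$ colour graphs, with vertex set $[N]\times[k]$. Then $G$ is triangle-free, and its number of vertices is
$$kN\le3k\cdot k!\le k^{2k}\le h.$$

The $N$ tuples $((v,1),\dots,(v,k))$, for $v\in[N]$, form a clique in $G^k$. Applying a homomorphism $G\to M^h(K_2)$ in each coordinate gives a clique of size $N$ in $(M^h(K_2))^k$. By Theorem 1,
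$$C_{\rm OR}(M^h(K_2))\ge N^{1/k}\ge c'\,\frac{\sqrt{\log h}}{(\log\log h)^3}.\qquad∎$$
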